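\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cK}{{\mathcal{K}}}

\begin{document}
\title[Strong factorization along families of valuations]{Strong
factorization along compact families of valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Oda's conjecture predicts that two nonsingular fans with the same
support can be made equal by smooth star subdivisions. Karu proved
that they can be made equal along one valuation. We show, in every
dimension, that a single sequence of smooth star subdivisions of each
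fan makes them equal along any given compact set of valuations with
rationally independent coordinates. In particular, Oda's conjecture
holds outside a set of arbitrarily small volume. We deduce a strong
factorization theorem for birational maps in characteristic zero along
compact families of monomial valuations.
\end{abstract}

\maketitle

\addtocounter{section}{-1}

\section{Introduction}

Consider a birational map $\phi: X_1\dashrightarrow X_2$ of smooth
projective varieties in characteristic zero, and diagrams
\[\begin{array}{ccc}
Y_1 & \dashrightarrow & Y_2\\
\downarrow & & \downarrow\\
X_1 & \stackrel{\phi}{\dashrightarrow} & X_2
\end{array}\]
whose vertical maps are compositions of blowups with smooth centers.
The strong factorization conjecture asks for such a diagram in which
the top map is an isomorphism. Tschinkel and Zhang \cite{TZ} have
recently proved it for threefolds. In higher dimensions it is open,
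although a factorization exists if blowups and blowdowns may alternate
\cite{AKMW,Wlodarczyk}.

The conjecture is known to hold along each single valuation, by the
work of Christensen \cite{Christensen}, Cutkosky \cite{Cutkosky} and
Karu \cite{Karu}; see also \cite{CS}. In these results the blowups are
local and depend on the valuation. We construct one global diagram
that works for a whole family of valuations.

Let $Z$ be any smooth projective model of the function field, with a
simple normal crossings divisor $D$. A stratum of $D$ of codimension
$r$ and a weight vector in $\RR_{>0}^r$ determine a monomial valuation
\cite[\S3]{JM}. Choose for every stratum a compact set of weight
vectors, each having rationally independent coordinates. We call the
resulting set of valuations a {\em compact family} on $(Z,D)$. Such a
family can occupy all but an arbitrarily small part of the volume of
every simplex in the dual complex of $D$.

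\begin{theorem}\label{thm1}
Let $\phi:X_1\dashrightarrow X_2$ be as above, and let $\cK$ be a
compact family of valuations on $(Z,D)$. There are sequences of
blowups with smooth centers $Y_1\to X_1$ and $Y_2\to X_2$ such that
every $\nu\in\cK$ dominates the same local ring on $Y_1$ as on $Y_2$.
If $U$ is a common open subset of $X_1$, $X_2$ and $Z\setminus D$,
then the centers can be chosen disjoint from $U$.
\end{theorem}

The toric case of the conjecture is due to Oda \cite{Oda}; see also
\cite{DK}. It says that two nonsingular fans with the same support
have a common refinement by smooth star subdivisions. It is proved in
dimension $3$ in \cite{TZ}, and Adiprasito and Pak \cite{AP} proved in
all dimensions the variant that allows weighted subdivisions and
singular fans. For smooth subdivisions in arbitrary dimension, Karu
\cite[Theorem~0.2]{Karu} showed that one can match the two cones
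containing a given vector with rationally independent coordinates.
That is the one-point case of our main result:

\begin{theorem}\label{thm2}
Let $\Sigma_1,\Sigma_2$ be nonsingular fans in $\RR^n$, and let
$K\subset|\Sigma_1|\cap|\Sigma_2|$ be a compact set of vectors with
rationally independent coordinates. There are fans $\Delta_1$ and
$\Delta_2$, obtained from $\Sigma_1$ and $\Sigma_2$ by finite
sequences of smooth star subdivisions, such that every $v\in K$ lies
in a cone belonging to both $\Delta_1$ and $\Delta_2$.
\end{theorem}

In Section~\ref{sec-dep} we allow rationally dependent coordinates,
and show that the cones common to $\Sigma_1$ and $\Sigma_2$ can be
left untouched. This leads to the following approximate forms of Oda's
conjecture. Call $v\in\RR^n$ a {\em Liouville vector} if for every $j$
there is an integral linear form $\ell$ with
$0<|\ell(v)|<(2|\ell|)^{-j}|v|$.

\begin{corollary}\label{cor}
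Let $\Sigma_1,\Sigma_2$ be nonsingular fans in $\RR^n$ with the same
support.
\begin{enumerate}
\item For every finite Borel measure on the support and every
$\varepsilon>0$, there are finite sequences of smooth star
subdivisions of the two fans after which the common cones cover the
support up to a set of measure less than $\varepsilon$.
\item There are sequences of fans
$\Sigma_i=\Sigma_i^0,\Sigma_i^1,\ldots$ for $i=1,2$, each fan obtained
from the previous one by smooth star subdivisions, such that every
non-Liouville vector in the support lies in a common cone of
$\Sigma_1^j$ and $\Sigma_2^j$ for all large $j$. The exceptional
vectors form a set of Hausdorff dimension at most $n-1$.
\end{enumerate}
\end{corollary}

Karu's theorem and compactness give finitely many local factorizations
that cover $K$. They subdivide the same cones in different ways,
however, and merging two sequences of subdivisions is Oda's problem
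itself. We follow instead the plan of Karu's proof: arrange that a
fixed vector $w$ is a difference of two generators, project along $w$,
and use induction on the dimension. The main new step is
Proposition~\ref{prop-align}, which achieves this relation in all cones
meeting $K$ at once, although subdividing one cone also subdivides its
neighbors. In dimension $3$ we use Christensen's algorithm, with the
steps ordered as in the longest-edge bisection of planar meshes; the
determinants that we bound there are also those controlled in
\cite{TZ}. In higher dimensions we subdivide toward a vertex placed
inside each cone. The use of such vertices, one cone at a time, is
taken from the anchors and sheddings of \cite{AP}.

\begin{remark}
Oda's conjecture is Theorem~\ref{thm2} with $K$ replaced by the set of
all unit vectors in the common support, and we do not prove it. Our
method cannot reach that case as it stands. A wall whose primitive
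equation $\ell$ satisfies $|\ell(w)|\geq 2$ is a union of walls in
every subdivision, and in a cone adjacent to such a wall $w$ is never
a difference of two generators. Note also that Theorem~\ref{thm1}
concerns monomial valuations, while the theorem of Cutkosky and Karu
applies to an arbitrary single valuation.
\end{remark}

\section{Factorization of fans along a compact set}\label{sec-toric}

Let $N=\ZZ^n$ and $N_\RR=N\otimes\RR$. Lengths and angles are
Euclidean, with respect to a fixed basis of the lattice in question.
All fans are finite and nonsingular. The {\em generators} of a cone or
a fan are the primitive vectors on its rays, and the {\em barycenter}
of a cone $\gamma=\langle u_1,\ldots,u_k\rangle$ is $u_1+\ldots+u_k$.
The {\em star subdivision at $\gamma$}, for $k\geq2$, replaces every
cone containing $\gamma$ by the $k$ cones obtained by substituting the
barycenter for one of the $u_i$, together with their faces. We call
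$\gamma$ the {\em center}. A {\em blowup} of a fan is the result of a
finite sequence of star subdivisions.

For $v\in|\Sigma|$ let $\Sigma(v)$ be the smallest cone of $\Sigma$
containing $v$. For $K\subset|\Sigma|$ let $\Sigma_K$ be the subfan
formed by the cones $\Sigma(v)$, $v\in K$, and their faces. A vector is
{\em generic} if it lies in no rational hyperplane. In that case
$\Sigma(v)$ has dimension $n$ and is the only cone containing $v$.
Generic vectors remain generic under projection to a nonzero quotient
lattice. Our compact sets never contain $0$, and only the rays through
their points matter. Two such sets are {\em separated} if no ray meets
both.

A blowup of a fan induces a blowup of each subfan. Conversely, a
blowup of a subfan extends to the whole fan by using the same centers,
and this changes no cone that has no ray in the subfan. We may
therefore replace $\Sigma$ by $\Sigma_K$ whenever it is convenient,
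and we may treat subfans without common rays independently.

\begin{lemma}[De Concini and Procesi \cite{DP}]\label{lem-fine}
Let $\Sigma$ be a fan.
\begin{enumerate}
\item Let $\psi$ be a function on $|\Sigma|$, linear on each cone and
integral on the generators. After finitely many star subdivisions at
$2$-dimensional cones on which $\psi$ changes sign, there is no cone on
which $\psi$ changes sign.
\item For every $\delta>0$ there is a blowup of $\Sigma$ all of whose
cones have angular diameter less than $\delta$.
\end{enumerate}
\end{lemma}

{\bf Proof.} Give a cone $\langle a,b\rangle$ with
$\psi(a)>0>\psi(b)$ the weight $\psi(a)-\psi(b)$, and subdivide at
such a cone of largest weight. We have $\psi(b)<\psi(a+b)<\psi(a)$.
Hence, if $\psi$ changes sign on a new cone $\langle a+b,c\rangle$,
its weight is less than that of one of the old cones
$\langle a,c\rangle$, $\langle b,c\rangle$. So the number of cones of
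the largest weight drops, and (1) follows. For (2), apply (1)
successively to the equations of finitely many rational hyperplanes
that cut $N_\RR$ into cones of small angular diameter. \qed

\medskip

By a {\em fine} blowup we mean one as in (2), with $\delta$
sufficiently small. If $K_1,\ldots,K_m$ are pairwise separated compact
sets, then after a fine blowup the subfans $\Sigma_{K_i}$ have no
common rays. Observe also that the hyperplanes used in the proof cut a
compact set of generic vectors into separated compact pieces of small
angular diameter.

For a primitive vector $w\in N$ let $\pi_w:N_\RR\to N_\RR/\RR w$ be the
projection. We say that an $n$-dimensional cone $\sigma$ is
{\em aligned with $w$} if two of its generators differ by $w$. Since a
difference of two basis vectors is primitive, this is the same as
saying that two generators have the same image under $\pi_w$. The
images of the generators then form a basis of $\pi_w(N)$.

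\begin{lemma}\label{lem-lift}
Let $\sigma$ be aligned with $w$, and let $\gamma$ be a face of
$\pi_w(\sigma)$ of dimension at least $2$. Star subdivide $\sigma$, in
any order, at the one or two faces whose generators map bijectively to
those of $\gamma$. Then every maximal cone of the result is aligned
with $w$, and projects onto a maximal cone of the star subdivision of
$\pi_w(\sigma)$ at $\gamma$.
\end{lemma}

{\bf Proof.} The new generators map to the barycenter of $\gamma$. A
maximal cone $\rho$ of the result contains none of the centers, so some
generator of $\gamma$ is not the image of a generator of $\rho$. Thus
the $n$ generators of $\rho$ map into the set of $n-1$ generators of
one maximal cone in the subdivision of $\pi_w(\sigma)$. They map onto
this set because their images span, and two of them have the same
image. \qed

\medskip

The next statement is the global form of the alignment lemma in
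\cite{Karu}.

\begin{proposition}\label{prop-align}
Let $n\geq3$, let $w\in N$ be primitive, and let $K\subset|\Sigma|$ be
a compact set of generic vectors. Then $\Sigma$ has a blowup in which
every cone meeting $K$ is aligned with $w$.
\end{proposition}

We prove it by induction on $n$.

\begin{lemma}\label{lem-dim3}
Proposition~\ref{prop-align} holds for $n=3$.
\end{lemma}

{\bf Proof.} Assume that $K$ is nonempty. Write $\pi=\pi_w$ and identify
$\pi(N)$ with $\ZZ^2$. Take a fine blowup and replace $\Sigma$ by
$\Sigma_K$, so that no cone contains $w$ or $-w$. Then no generator
maps to zero, and each maximal cone projects onto a strictly convex
$2$-dimensional cone. Define the {\em angle} of a cone
$\langle a,b\rangle$ to be the angle between $\pi(a)$ and $\pi(b)$, and
its {\em index} to be $|\det(\pi(a),\pi(b))|$. For a maximal cone
$\sigma$, let $d(\sigma)$ be the largest index of its facets.

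One {\em round} of the algorithm is the following. Among the
$2$-dimensional cones of largest angle choose one,
$\langle a,b\rangle$, of largest index. Star subdivide at all
$2$-dimensional cones whose generators have images $\pi(a),\pi(b)$.
Then replace $\Sigma$ by $\Sigma_K$.

By Lemma~\ref{lem-lift}, a round cuts an aligned cone into aligned
cones, and for these $d=1$. In a maximal cone that is not aligned, the
three generators have distinct images, so at most one facet is
subdivided. Say that $\sigma=\langle a,b,c\rangle$ is such a cone,
subdivided at the facet $\langle a,b\rangle$ of index $m$. Since this
facet has the largest angle,
\[ \pi(c)=\alpha\pi(a)+\beta\pi(b),\qquad \alpha,\beta\geq0. \]
The other facets of $\sigma$ have indices $\alpha m$ and $\beta m$. The
two halves of $\langle a,b\rangle$ have index $m$, and the new facet
$\langle a+b,c\rangle$ has index $|\alpha-\beta|m$. We claim that
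\begin{equation}\label{eq-drop}
|\alpha-\beta|m<d(\sigma).
\end{equation}
This is clear if $\alpha,\beta>0$. If $\beta=0$, then
$\langle c,b\rangle$ has the same angle as $\langle a,b\rangle$, so
$\alpha\leq1$ by our choice, and $\alpha\neq1$ because
$\pi(c)\neq\pi(a)$. The case $\alpha=0$ is symmetric. In particular,
all indices stay bounded as we repeat the rounds.

Let $\theta_j<\pi$ be the largest angle after $j$ rounds. This sequence
does not increase, and we claim that it tends to $0$. Otherwise
$\sin\theta_j$ is bounded away from $0$, and the bound on the indices
bounds $|\pi(a)|\,|\pi(b)|$ for all centers. Then all generators that
ever occur have bounded images. For an initial cone $\sigma$, choose an
integral linear form positive on $\pi(\sigma)\setminus\{0\}$. The sum
of its values on the images of the three generators increases each
time a cone inside $\sigma$ is subdivided. So only finitely many
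subdivisions take place, which is absurd.

Suppose now that a cone that is not aligned remains after every round.
By K\"onig's lemma there is a chain
$\sigma_0\supseteq\sigma_1\supseteq\ldots$ of such cones, one for each
round, and by compactness they have a common point $v\in K$. The
numbers $d(\sigma_j)$ do not increase, so they are eventually equal to
some $d$. From then on, by \eqref{eq-drop}, every facet of
$\sigma_{j+1}$ of index $d$ lies in a facet of $\sigma_j$ of index $d$.
Hence one plane contains a facet of $\sigma_j$ for all large $j$. If
$\ell$ is its primitive equation, then the fixed number $|\ell(v)|>0$
is one of the coordinates of $v$ in the basis of generators of
$\sigma_j$.

On the other hand, write $v=b_1u_1+b_2u_2+b_3u_3$ in this basis. Each
$\pi(u_i)$ makes an angle at most $\theta_j$ with $\pi(v)$, whose
direction is irrational. Therefore $|\pi(u_i)|\to\infty$ as
$j\to\infty$, while
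\[ \cos\theta_j\sum_i b_i|\pi(u_i)|\leq|\pi(v)|. \]
So all three coordinates tend to $0$, a contradiction. \qed

\medskip

For the induction step, and again in the proof of Theorem~\ref{thm2},
we use the following construction. Let $\sigma$ be an $n$-dimensional
cone with barycenter $u$, and let $\Lambda$ be a blowup of the fan of
proper faces of $\sigma$. Joining the cones of $\Lambda$ to $u$ gives a
fan $u*\Lambda$ with support $\sigma$. Star subdividing it at a cone of
$\Lambda$ gives a fan of the same form. The projection $\pi_u$
identifies $\Lambda$ with a complete fan in the lattice $\pi_u(N)$,
compatibly with star subdivisions.

For each generator $z$ of $\Lambda$ we can insert the vectors
$z+u,z+2u,\ldots$ one after another. Let $z^+$ denote the last one
inserted so far, with $z^+=z$ at the start. A {\em pull at $z$} is the
star subdivision at $\langle u,z^+\rangle$; it inserts $z^++u$. Pulls
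at different generators can be interleaved in any order. At every
stage, the maximal cones containing $u$ are the cones
$\langle u,z_1^+,\ldots,z_{n-1}^+\rangle$, where
$\langle z_1,\ldots,z_{n-1}\rangle\in\Lambda$. A pull at $z_1$ splits
off from this cone the cone
\begin{equation}\label{eq-pull}
\langle z_1^++u,\ z_1^+,\ z_2^+,\ldots,z_{n-1}^+\rangle,
\end{equation}
which later pulls do not change.

\begin{lemma}\label{lem-star}
Let $n\geq4$, and assume Proposition~\ref{prop-align} in dimension
$n-1$. Let $K\subset\sigma$ be a compact set of generic vectors, and let
$e\in N$ be such that $u,e$ are part of a basis. By star subdivisions at
cones in $\partial\sigma$, followed by pulls, one can turn $u*\Lambda$
into a fan in which every cone meeting $K$ is aligned with both $u$
and $e$, and has no generator in $\partial\sigma$.
\end{lemma}

{\bf Proof.} Write $\pi=\pi_u$, and let $\beta$ be the inverse of the
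homeomorphism $\pi:\partial\sigma\to\pi(N_\RR)$. Rescale the points of
$K$ so that $|\pi(v)|=1$. Since $K$ is compact and lies in the interior
of $\sigma$, there is a constant $c>0$ such that
\[ v=\beta(\pi(v))+s(v)u,\qquad s(v)>2c, \]
for all $v\in K$.

If $x\in\pi(K)$, then $x$ is generic, so $u,e,\beta(x)$ are linearly
independent. Hence there is a real linear form $h$ with
\begin{equation}\label{eq-h}
h(u)=1,\qquad h(e)=0,\qquad -2c<h(\beta(x))<-c.
\end{equation}
After a small perturbation, the only lattice vectors on which $h$
vanishes are the multiples of $e$. The inequalities hold in a
neighborhood of $x$. We can therefore cut $\pi(K)$ into separated
compact pieces $P_1,\ldots,P_m$ and choose such forms $h_1,\ldots,h_m$
so that $h_i$ satisfies \eqref{eq-h} for all unit vectors $x$ near
$P_i$. Then $h_i>0$ on $K_i=K\cap\pi^{-1}(P_i)$.

Let $\Lambda_i\subset\Lambda$ be the subfan corresponding to
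$\pi(\Lambda)_{P_i}$. After a fine blowup of $\pi(\Lambda)$, the
$\Lambda_i$ have no common rays, and
\begin{equation}\label{eq-bottom}
h_i(z)<-1\quad\text{for every generator $z$ of $\Lambda_i$.}
\end{equation}
Indeed, the direction of $\pi(z)$ is close to $P_i$. This gives
$h_i(z)<-c|\pi(z)|$. It also gives $|\pi(z)|>1/c$, because the finitely
many nonzero lattice vectors of length at most $1/c$ have directions
outside the compact set $P_i$. Both properties of the $\Lambda_i$ are
preserved by further blowups. By Proposition~\ref{prop-align} in
dimension $n-1$, we may assume in addition that the maximal cones of
each $\pi(\Lambda_i)$ are aligned with $\pi(e)$.

Fix a large number $H$. For each $i$, insert by pulls all the vectors
$z+ku$, with $z$ a generator of $\Lambda_i$, $k\geq1$ and
$h_i(z+ku)\leq H$, in nondecreasing order of $h_i$. As $H$ grows, the
cones over $\Lambda_i$ that contain $u$ shrink to the ray of $u$. We
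take $H$ so large that they miss $K$.

Let $\rho$ be a cone of the resulting fan that meets $K_i$, and write
$h=h_i$. It lies over a cone
$\langle z_1,\ldots,z_{n-1}\rangle\in\Lambda_i$, and it was split off
when some vector $y$ was inserted. Thus
\[ \rho=\langle y,z_1^+,\ldots,z_{n-1}^+\rangle, \]
where the $z_j^+$ are taken just before that pull. By \eqref{eq-pull},
$\rho$ is aligned with $u$. For each $j$, either $z_j^+=z_j$ and
$h(z_j^+)<-1$, or $z_j^+$ was inserted before $y$ and
$h(z_j^+)\leq h(y)$. Since $h$ is positive somewhere on $\rho$, it
follows that $h(y)>0$. Moreover, $z_j^++u$ was not inserted before $y$.
Hence
\begin{equation}\label{eq-level}
h(y)-1\leq h(z_j^+)\leq h(y)\qquad\text{for all $j$.}
\end{equation}
Comparing with \eqref{eq-bottom}, we see that $z_j^+\neq z_j$. So $\rho$
has no generator in $\partial\sigma$.

Choose $j,l$ with $\pi(z_j)-\pi(z_l)=\pi(e)$. Then
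\[ z_j^+-z_l^+=e+ku,\qquad k=h(z_j^+)-h(z_l^+)\in\ZZ. \]
If $k=0$, then $\rho$ is aligned with $e$. Otherwise \eqref{eq-level}
shows that $k=\pm1$, and that $h$ takes the value $h(y)$ at one of
$z_j^+,z_l^+$. This generator differs from the generator $y$ by a
multiple of $e$, so again $\rho$ is aligned with $e$. \qed

\medskip

{\bf Proof of Proposition~\ref{prop-align}.} By Lemma~\ref{lem-dim3} we
may assume that $n\geq4$ and that the proposition holds in dimension
$n-1$. Replace $\Sigma$ by $\Sigma_K$.

Suppose that for each maximal cone $\sigma$, with barycenter
$u_\sigma$, we are given a vector $e_\sigma$ such that
$u_\sigma,e_\sigma$ are part of a basis. Star subdivide at all maximal
cones, and apply Lemma~\ref{lem-star} to these cones one after another.
The work in one cone affects the others only through centers in their
boundaries. So a cone still to be treated keeps a subdivision of the
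form $u_\sigma*\Lambda$, and in a cone already treated, the cones
meeting $K$ do not change. At the end, every cone meeting
$K\cap\sigma$ is aligned with $u_\sigma$ and $e_\sigma$.

We would like to take $e_\sigma=w$, but $u_\sigma,w$ need not be part
of a basis. We therefore run this procedure twice. The first time,
choose $e_\sigma$ so that $w$ lies in
$E_\sigma=\ZZ u_\sigma+\ZZ e_\sigma$. This is possible because
$u_\sigma$ is primitive. Then replace $\Sigma$ by $\Sigma_K$.

Let $\rho\subset\sigma$ be a maximal cone of the new fan. Two different
pairs of its generators become equal modulo $E_\sigma$. So its
generators map onto a basis of $N/E_\sigma\simeq\ZZ^{n-2}$, and in this
basis the barycenter $b$ of $\rho$ has, up to order, the coordinates
\[ (3,1,\ldots,1)\qquad\text{or}\qquad(2,2,1,\ldots,1). \]
Star subdivide at every such $\rho$. The new maximal cones in $\rho$
have barycenters $2b-x$, where $x$ is a generator of $\rho$. Since
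$n-2\geq2$, the coordinates of $2b-x$ in $N/E_\sigma$ include a $1$, or
the pair $5,2$, or the pair $3,4$. Thus $2b-x$ is primitive in
$N/E_\sigma$, hence also in $N/\ZZ w$. In other words, $2b-x$ and $w$
are part of a basis. We can now run the procedure a second time, with
$e=w$ in every cone. \qed

\medskip

The projections of the aligned cones may overlap, so they need not
form a fan. We therefore use the induction hypothesis of
Theorem~\ref{thm2} in the following form.

\begin{lemma}\label{lem-sheets}
Assume Theorem~\ref{thm2} in dimension $n$. Let $\Delta$ be a fan in a
lattice $L$, and let $p:L\to N$ be a homomorphism that maps the
generators of every maximal cone bijectively to a basis of $N$. Let
$K\subset N_\RR$ be a compact set of generic vectors. Then $\Delta$ has
a blowup in which any two maximal cones whose images contain the same
point of $K$ have the same image.
\end{lemma}

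{\bf Proof.} Let $\sigma_1,\ldots,\sigma_m$ be the maximal cones. For
$S\subset\{1,\ldots,m\}$, let $K_S$ be the set of $v\in K$ that lie in
$p(\sigma_i)$ exactly for $i\in S$. It is compact, because $K$ misses
the boundaries of the cones $p(\sigma_i)$. For $i\in S$ put
$K_{S,i}=\sigma_i\cap p^{-1}(K_S)$, a compact subset of the relative
interior of $\sigma_i$. These sets are pairwise separated. After a fine
blowup the subfans $\Delta_{K_{S,i}}$ have no common rays, and $p$ maps
each of them isomorphically onto a fan in $N$ whose support contains
$K_S$.

Fix $S$. By Theorem~\ref{thm2}, after further blowups the subfans
$\Delta_{K_{S,i}}$ for the first two elements $i$ of $S$ have the same
image. From now on we perform the same star subdivisions in both, and
treat them as one fan. We then match this fan with the third one, and
so on. Different sets $S$ are treated independently. \qed

\medskip

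{\bf Proof of Theorem~\ref{thm2}.} Every nonsingular fan is a subfan of
a complete nonsingular fan: complete it \cite{Sumihiro}, and resolve
the result without changing its nonsingular cones
\cite[Theorem~11.1.9]{CLS}. So we may assume that $\Sigma_1$ and
$\Sigma_2$ are complete. For $n\leq2$ it is classical that they have a
common blowup \cite{Oda}. Let $n\geq3$, and assume the theorem in
dimension $n-1$.

We may also assume that $\Sigma_1$ is projective. This means that there
is a convex function $f$ on $N_\RR$ which agrees on each maximal cone
$\sigma$ with a linear function $\ell_\sigma$, and satisfies
$f>\ell_\sigma$ outside $\sigma$. To arrange this, let
$\ell_1,\ldots,\ell_s$ be equations of the walls of $\Sigma_1$, and take
a blowup on whose cones they do not change sign. Like any blowup, it
carries a piecewise linear function that is strictly convex across the
walls interior to the old maximal cones. Adding a large multiple of
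$\sum_i|\ell_i|$ makes this function strictly convex across all walls.
Later star subdivisions preserve projectivity
\cite[Proposition~11.1.6]{CLS}.

For a maximal cone $\tau$ of $\Sigma_2$, the compact set $K\cap\tau$
lies in the interior of $\tau$. After a fine blowup of $\Sigma_1$, the
same is true of all generators of $(\Sigma_1)_{K\cap\tau}$. Star
subdivide $\Sigma_2$ at every $\tau$. We now treat the cones $\tau$ one
at a time. In treating $\tau$, we subdivide $\Sigma_1$ only at cones
inside the support of $(\Sigma_1)_{K\cap\tau}$, and $\Sigma_2$ only at
cones in $\partial\tau$ and by pulls toward the barycenter $w$ of
$\tau$. These operations do not change the cones matched earlier. Also,
when the turn of $\tau$ comes, the restriction of $\Sigma_2$ to $\tau$
has the form $w*\Lambda$.

Write $\pi=\pi_w$ and $\Sigma=(\Sigma_1)_{K\cap\tau}$. By
Proposition~\ref{prop-align}, we may assume that all maximal cones of
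$\Sigma$ are aligned with $w$. We first match their projections with
cones of $\pi(\Lambda)$.

Let $B$ be the set of images under $\pi$ of the generators of $\Sigma$,
and let $p:\ZZ^B\to\pi(N)$ be the tautological map. For a generator $x$
of $\Sigma$, let $q(x)\in\ZZ^B$ be the basis vector indexed by $\pi(x)$.
The images under $q$ of the generators of each cone of $\Sigma$ span a
coordinate cone, and these cones form a fan $\bar\Sigma$ in $\ZZ^B$.
We have:
\begin{itemize}
\item[$(*)$] The maximal cones of $\Sigma$ are aligned with $w$, the map
$q$ sends the generators of each of them onto the generators of a
maximal cone of $\bar\Sigma$, and $p\circ q=\pi$.
\end{itemize}
Any star subdivision of $\bar\Sigma$, say at $\gamma$, can be lifted so
that $(*)$ is preserved. Namely, subdivide $\Sigma$ at all cones whose
generators are mapped by $q$ bijectively to those of $\gamma$, and send
the new generators to the barycenter of $\gamma$. Then $(*)$ follows
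from Lemma~\ref{lem-lift}, applied to each maximal cone.

Apply Lemma~\ref{lem-sheets} in dimension $n-1$ to the union of
$\bar\Sigma$ and $\Lambda$ in $\ZZ^B\oplus N$, the map given by $p$ and
$\pi$, and the set $\pi(K\cap\tau)$. Lift the resulting blowup of
$\bar\Sigma$ to $\Sigma$, and replace $\Sigma$ by $\Sigma_{K\cap\tau}$.
Now every maximal cone of $\Sigma$ is aligned with $w$ and projects onto
a maximal cone of $\pi(\Lambda)$. In particular, every generator of
$\Sigma$ has the form $z+kw$, with $z$ a generator of $\Lambda$ and
$k\in\ZZ$. Here $k\geq1$, because these generators lie in the interior
of $\tau$. Let $m$ be an upper bound for the integers $k$ that occur.

It remains to produce all cones of $\Sigma$ from $w*\Lambda$ by pulls.
Let $f$ be a convex function as above for the current fan $\Sigma_1$,
and put
\[ t(x)=f(x)-f(x-w). \]
By convexity, $t(z+kw)$ is nondecreasing in $k$. So we can insert by
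pulls all the vectors $z+kw$, with $z$ a generator of $\Lambda$ and
$1\leq k\leq m$, in nondecreasing order of $t$, breaking ties by $k$.

Let $\sigma=\langle x_0,x_1,\ldots,x_{n-1}\rangle$ be a maximal cone of
$\Sigma$, with $x_0=x_1+w$. Let
$\langle z_1,\ldots,z_{n-1}\rangle\in\Lambda$ be the cone with
$\pi(z_i)=\pi(x_i)$. For $i\geq2$ the vectors
$x_i\pm w=x_i\pm(x_0-x_1)$ lie outside $\sigma$, and therefore
\[ t(x_i)<\ell_\sigma(w)=t(x_0)<t(x_i+w). \]
Thus, just before $x_0$ is inserted, we have $z_i^+=x_i$ for $i\geq2$,
and also $z_1^+=x_1$. By \eqref{eq-pull}, this pull splits off the cone
$\sigma$. Hence $\Sigma$ becomes a subfan of $\Sigma_2$, which completes
the treatment of $\tau$. \qed

\subsection{Vectors in rational subspaces.}\label{sec-dep}

For $v\in N_\RR$ let $V(v)$ be the smallest rational subspace containing
$v$. Then $v$ is generic with respect to the lattice $N\cap V(v)$.

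\begin{theorem}\label{thm3}
Let $\Sigma_1,\Sigma_2$ be fans, and let
$K\subset|\Sigma_1|\cap|\Sigma_2|$ be a finite union of compact sets, on
each of which $V(v)$ is constant. There are blowups $\Delta_i$ of
$\Sigma_i$ such that $\Delta_1(v)=\Delta_2(v)$ for all $v\in K$, and such
that no cone common to $\Sigma_1$ and $\Sigma_2$ is subdivided.
\end{theorem}

{\bf Proof.} An integral linear form vanishes at $v$ only if it vanishes
on $V(v)$, so its sign is locally constant on $K$. Hence the cones
$\Sigma_i(v)$ are locally constant on $K$. Remove from $K$ the open and
closed subset where $\Sigma_1(v)=\Sigma_2(v)$. These points need no
attention, provided that we subdivide no common cone.

For each $i$, consider the cones $\sigma=\Sigma_i(v)$, $v\in K$, of
dimension at least $2$, in order of decreasing dimension. The part
$K_\sigma$ of $K$ in the relative interior of $\sigma$ is compact. Star
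subdivide at $\sigma$. On the resulting subdivision of $\sigma$, let
$\psi$ be the piecewise linear function equal to $-1$ on the generators
of $\sigma$ and to a large integer on the barycenter, so that $\psi>0$
on $K_\sigma$. Apply Lemma~\ref{lem-fine}(1) to $\psi$. None of the
centers lies in $\partial\sigma$. Afterwards $\psi\geq0$ on the smallest
cones containing the points of $K_\sigma$, so these cones meet
$\partial\sigma$ only at $0$.

From now on we work in the subfans $(\Sigma_i)_K$. Then every center,
before or after this point, has its relative interior in the relative
interior of an original cone that is not common to the two fans. Since
faces of common cones are common, no common cone is subdivided.

Write $K$ as the union of the separated compact sets
$K_V=\{v\in K: V(v)=V\}$. Apply Lemma~\ref{lem-fine}(1) to equations of
the subspaces $V$, and then take fine blowups. Now $(\Sigma_i)_{K_V}$ is
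a fan in the lattice $N\cap V$, and for fixed $i$ these subfans have no
common rays. Apply Theorem~\ref{thm2} in each $V$. \qed

\medskip

{\bf Proof of Corollary~\ref{cor}.} The origin lies in a common cone.
The rest of the support is the union of countably many Borel sets, on
each of which $V(v)$ is constant. By inner regularity, finitely many
compact subsets of these sets cover it up to a set of measure less than
$\varepsilon$. So (1) follows from Theorem~\ref{thm3}.

For (2), enumerate the nonzero rational subspaces as $V_1,V_2,\ldots$.
Let $K_{l,j}$ be the set of unit vectors $v\in V_l\cap|\Sigma_1|$ such
that $|\ell(v)|\geq(2|\ell|)^{-j}$ for every integral form $\ell$ that
does not vanish on $V_l$. This set is compact, it increases with $j$, and
$V(v)=V_l$ on it. Obtain $\Sigma_1^j,\Sigma_2^j$ from
$\Sigma_1^{j-1},\Sigma_2^{j-1}$ by applying Theorem~\ref{thm3} to
$\bigcup_{l\leq j}K_{l,j}$. Every non-Liouville unit vector in the
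support lies in this union for all large $j$.

Finally, for each $j$ the Liouville vectors in the unit ball lie in the
union of the slabs $|\ell(v)|<r_\ell$, where $\ell\neq0$ and
$r_\ell=(2|\ell|)^{-j}$. Each slab is covered by $O(r_\ell^{1-n})$ balls
of radius $r_\ell$. For $s>n-1$, the sum $\sum_\ell r_\ell^{s+1-n}$ tends
to $0$ as $j\to\infty$. This gives the bound on the Hausdorff dimension.
\qed

\section{Factorization for varieties}\label{sec-var}

In this section we deduce Theorem~\ref{thm1} from
Lemma~\ref{lem-sheets}, which now holds in every dimension.

Let $D_j$, $j\in J$, be the components of $D$. Let $\eta$ be the generic
point of a component of $\bigcap_{j\in I}D_j$, where $I\subset J$ has $r$
elements, and let $z_j$, $j\in I$, be local equations at $\eta$. Let $\nu$
be the monomial valuation at $\eta$ with rationally independent weights
$v_j=\nu(z_j)$. Distinct monomials have distinct values, so every nonzero
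element of $\cO_{Z,\eta}$ is a unit times a monomial, plus an element of
larger value. Thus $\nu$ has value group $\bigoplus_{j\in I}\ZZ v_j$, and
its residue field is the residue field $\kappa(\eta)$ of $\eta$.

The following lemma is standard; compare \cite[\S3]{JM}. For these
valuations it takes the place of the monomialization theorem of
\cite{Cutkosky}.

\begin{lemma}\label{lem-ring}
Let $g:Y\to Z$ be a birational morphism from a smooth projective variety,
such that $g^{-1}(D)$ has simple normal crossings. The center $y$ of
$\nu$ on $Y$ lies on exactly $r$ components $E_1,\ldots,E_r$ of
$g^{-1}(D)$. If $a_{jl}$ is the multiplicity of $E_l$ in $g^*D_j$, then
the vectors $a_l=(a_{jl})_{j\in I}$ form a basis of $\ZZ^I$. The ring
$\cO_{Y,y}$ is determined by $\nu$ and this basis.
\end{lemma}

{\bf Proof.} The field $\kappa(y)$ lies between $\kappa(\eta)$ and the
residue field of $\nu$. So $\kappa(y)=\kappa(\eta)$, and $y$ has
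codimension $r$. Let $y_1,\ldots,y_s$, $s\leq r$, be equations of the
components of $g^{-1}(D)$ through $y$. Up to units,
\[ z_j=y_1^{a_{j1}}\cdots y_s^{a_{js}}. \]
Hence the $\nu(y_l)$ generate the value group, which is free on the
$v_j$. It follows that $s=r$ and $\det(a_{jl})=\pm1$. In particular, the
$y_l$ are regular parameters of $\cO_{Y,y}$.

Let $m_1,\ldots,m_r$ be the basis dual to $a_1,\ldots,a_r$, and let $A$
be the localization of $\cO_{Z,\eta}[z^{m_1},\ldots,z^{m_r}]$ at the
center of $\nu$. Each $z_j$ is a nonconstant monomial in the $z^{m_l}$.
So the $z^{m_l}$ generate the maximal ideal of $A$, and the residue field
of $A$ is $\kappa(\eta)$. Since $z^{m_l}$ is a unit times $y_l$, the ring
$\cO_{Y,y}$ dominates $A$, and the induced map of completions is
surjective. Its target has dimension $r$ and its source has embedding
dimension at most $r$. So the source is regular of dimension $r$, and the
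map is an isomorphism. By faithful flatness,
$\cO_{Y,y}\subset\hat A\cap\operatorname{Frac}(A)=A$. \qed

\medskip

{\bf Proof of Theorem~\ref{thm1}.} By Hironaka's principalization theorem
\cite{Hironaka}, after blowups with smooth centers we may assume that the
maps $g_i:X_i\dashrightarrow Z$ are morphisms, and that the divisors
$g_i^{-1}(D)$ have simple normal crossings. These centers lie over the
indeterminacy loci or over $D$, so they miss $U$.

Let $L$ be the free abelian group on the disjoint union of the sets of
components of $g_1^{-1}(D)$ and $g_2^{-1}(D)$. Let $\Delta$ be the fan in
$L$ whose cones are spanned by the sets of components that have a common
point in $X_1$ or in $X_2$. Define $p:L\to\ZZ^J$ by sending a component
to the vector of its multiplicities in the divisors $g_i^*D_j$. For
$\nu\in\cK$ and $i=1,2$, let $t_i(\nu)\in|\Delta|$ be the vector whose
coordinates are the values of $\nu$ on local equations of the components
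of $g_i^{-1}(D)$. Then $p(t_1(\nu))=p(t_2(\nu))$ is the weight vector of
$\nu$.

A blowup $\Delta'$ of $\Delta$ determines sequences of blowups
$Y_i\to X_i$ with smooth centers lying over $D$, as in \cite{KKMS}. For
each star subdivision, we blow up the intersection of the divisors
attached to the generators of the center, and attach the exceptional
divisor to the barycenter. (These intersections and divisors may be
disconnected, which does no harm.) In local coordinates this is a toric
blowup. Consequently, the preimage of $D$ keeps simple normal crossings,
$p$ also gives the multiplicities of the new divisors, and
$\Delta'(t_i(\nu))$ is generated by the divisors through the center of
$\nu$ on $Y_i$. By Lemma~\ref{lem-ring}, it is enough to find $\Delta'$
such that
\begin{equation}\label{eq-goal}
p\bigl(\Delta'(t_1(\nu))\bigr)=p\bigl(\Delta'(t_2(\nu))\bigr)
\qquad\text{for all $\nu\in\cK$.}
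\end{equation}

For nonempty $I\subset J$, let $\cK_I$ be the set of valuations in $\cK$
whose center on $Z$ lies on exactly the components $D_j$, $j\in I$. Their
weights form a compact set $K_I\subset\RR^I_{>0}$ of generic vectors. Let
$\Delta_I$ be the subfan formed by the cones $\Delta(t_i(\nu))$, for
$\nu\in\cK_I$ and $i=1,2$, and their faces. By Lemma~\ref{lem-ring}, $p$
maps the generators of each maximal cone of $\Delta_I$ bijectively to a
basis of $\ZZ^I\subset\ZZ^J$. So the sets
\[ T_I=|\Delta_I|\cap p^{-1}(K_I) \]
are compact. They are pairwise separated, because the vectors in $p(T_I)$
have support $I$. After a fine blowup, the subfans $\Delta_{T_I}$ have no
common rays. Apply Lemma~\ref{lem-sheets} to each of them, with the
lattice $\ZZ^I$ and the set $K_I$. Since $t_1(\nu),t_2(\nu)\in T_I$ for
$\nu\in\cK_I$, the resulting blowup satisfies \eqref{eq-goal}. \qed

\end{document}
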